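\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\MA}{\operatorname{MA}}

\begin{document}

\title{Complete Calabi-Yau metrics with maximally degenerate boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete Calabi-Yau metric on the complement of every log canonical anticanonical divisor in a birationally superrigid Fano manifold of index one. In each dimension $n\geq3$ this gives metrics of holonomy $SU(n)$ whose volume form is maximally degenerate at infinity. We also solve the Tian-Yau problem for a family of simple normal crossing pairs with zero-dimensional strata, with a polynomial rate of convergence to a flat model.
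\end{abstract}

\maketitle

\section{Introduction}

Yau's solution of the Calabi conjecture \cite{Yau} led to the question of when the complement of an anticanonical divisor $D$ in a Fano manifold $M$ carries a complete Calabi-Yau metric. For smooth $D$ such a metric was found by Tian and Yau \cite{TY}, and Chen \cite{Chen} produced one in every K\"ahler class. For singular $D$ the question is known as the Tian-Yau problem \cite{CL}. The expected geometry is governed by the following integer.

\begin{definition}
Let $X\subset\CC^m$ be a smooth affine variety of dimension $n\geq2$ with a nowhere vanishing algebraic $n$-form $\Omega$. A \emph{polar divisor} is a prime divisor, on some simple normal crossing compactification of $X$, along which $\Omega$ has a pole. We say that $(X,\Omega)$ is \emph{logarithmic} if polar divisors exist and all these poles are simple. Its \emph{depth} $k$ is the largest number of polar divisors through one point of such a compactification.
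\end{definition}

The Tian-Yau metrics have depth one, and the metrics of Collins-Li \cite{CL} have depth $2<n$. Both are modeled on a torus bundle over a compact Calabi-Yau manifold of dimension $n-k$. In the \emph{maximally degenerate} case $k=n$, which is the one relevant to mirror symmetry, there is no such manifold to build on. The examples known to us in that case are flat tori, hyperk\"ahler manifolds such as those in \cite{BB,Hein}, and their products and finite quotients. We give an algebraic criterion for existence that applies in every depth.

Put $t=\log(2+|z|)$ on $X$. For a regular function $f\neq0$, let $\deg f$ be the least $d$ such that $\log|f|\leq d\,t+O(1)$.

\begin{definition}\label{def:poles}
We say that $(X,\Omega)$ has \emph{uniform poles} if there is $\delta>0$ such that every regular function $f\neq 0$ has a pole of order at least $\delta\deg f$ along every polar divisor.
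\end{definition}

This does not depend on the embedding. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $(X,\Omega)$ be logarithmic of depth $k$, with uniform poles. Then $X$ carries a complete K\"ahler metric $\omega=dd^c\varphi$ with $\omega^n=i^{n^2}\Omega\wedge\overline\Omega$. If $r$ is the distance to a fixed point, then at infinity
\[
\varphi\asymp r^2\asymp t^{1+\frac kn},\qquad \operatorname{Vol}B(r)\asymp r^{\frac{2nk}{n+k}}.
\]
\end{theorem}

The hypothesis follows from the Noether-Fano inequality. This settles the Tian-Yau problem on superrigid Fano manifolds, for arbitrary log canonical singularities of $D$.

\begin{corollary}\label{cor:rigid}
Let $M$ be a birationally superrigid Fano manifold with $\operatorname{Pic}M=\mathbb ZK_M$. For every $D\in|-K_M|$ such that $(M,D)$ is log canonical, the conclusion of Theorem \ref{thm:main} holds on $M\setminus D$.
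\end{corollary}

For $n\geq3$ this covers all smooth hypersurfaces of degree $n+1$ in $\PP^{n+1}$ \cite{IM,dF}. It also covers all smooth complete intersections of index one and codimension at most $n/10$ \cite{Zh}. For instance, if $P$ is a general polynomial of degree $n$, then
\begin{equation}\label{eq:example}
X=\{z_0z_1\cdots z_n+z_1^{n+1}+\dots+z_n^{n+1}+P(z)=0\}\subset\CC^{n+1}
\end{equation}
has depth $n$. Its metric has volume growth $r^n$ and holonomy $SU(n)$; see Section \ref{sec:discussion}.

Our second theorem treats simple normal crossing pairs of depth $n$ that do not have uniform poles. Let $\pi:M\to(\PP^1)^n$ be a double cover branched along a smooth divisor of degree $(2,\dots,2)$ that is transverse to all strata of $\sum\{z_i=\infty\}$. Then $M$ is Fano, and $D=\pi^*\sum\{z_i=\infty\}$ is a simple normal crossing anticanonical divisor.

\begin{theorem}\label{thm:cover}
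For every such pair and all $c_1,\dots,c_n>0$, there is a complete Calabi-Yau metric $dd^c\varphi$ on $M\setminus D$ such that, for some $\delta>0$,
\[
\varphi=\varphi_c+O(t^{2-\delta}),\qquad \varphi_c=\tfrac12\sum c_i(\log^+|z_i|)^2 .
\]
On each region $\{\min_i\log|z_i|\geq\eta t\}$, $\eta>0$, it differs from the flat metric $dd^c\varphi_c$ by $O(t^{-\delta})$.
\end{theorem}

Our argument loosely resembles the method of Chen \cite{Chen}. There, separation of variables on the Calabi model shows that the mode which is constant along the compact directions carries the leading growth of the potential. The error is then reduced by iteration. We work directly with the nonlinear equation, since in general we have no model metric at which to linearize. Completeness comes from a gradient estimate, which takes the place of the Tian-Yau-Hein existence theorem.

\begin{remark}
We do not settle the Tian-Yau problem for all pairs. For example, neither theorem applies to the complement of a nodal plane cubic. We claim no new metrics when $n=2$.
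\end{remark}

\subsection*{Outline of the paper}
Section \ref{sec:model} introduces a cylindrical background metric and proves uniform estimates on it. Section \ref{sec:separation} separates variables for solutions of Dirichlet problems on large domains. In Section \ref{sec:growth} we use uniform poles to pass a two-sided bound from each scale to the next smaller one. Section \ref{sec:existence} proves Theorem \ref{thm:main} and Corollary \ref{cor:rigid}, and Section \ref{sec:rate} proves Theorem \ref{thm:cover}. Section \ref{sec:discussion} contains examples and questions.

Throughout, $dd^c=\frac i\pi\partial\bar\partial$, $\mu=i^{n^2}\Omega\wedge\overline\Omega$ and $\alpha=1+k/n$. We write psh for plurisubharmonic. The positive constants $c$ and $C$ may change from line to line.

\subsection*{Other works on the Tian-Yau problem}
The closest earlier result is that of Collins-Li \cite{CL}, for two proportional components. Collins-Tong-Yau \cite{CTY} and Collins-Firester-Tong \cite{CFT} solved real Monge-Amp\`ere equations designed as models for $k<n$ ample components. Song \cite{Song} studied K3 divisors with ADE contractions. Li-Liu-Viaclovsky \cite{LLV} recovered the Tian-Yau metric as a bubble of K\"ahler-Einstein metrics on exhausting domains.

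Several of our tools come from elsewhere. The comparison of K\"ahler potentials with convex functions through Skoda integrability is due to Y.~Li \cite{Li}. Lemma \ref{lem:abp} is B\l ocki's argument \cite{Bl}, and Lemma \ref{lem:poles}(2) is an Izumi-type estimate of the kind proved in \cite{BFJ}. The gradient estimate is in the style of Cheng-Yau \cite{CY}. The auxiliary equation in the volume estimate follows Guo-Song \cite{GS}. The iteration in Section \ref{sec:rate} follows Caffarelli's perturbation method \cite{Ca}.

\section{The cylindrical model space}\label{sec:model}

\subsection{Logarithmic coordinates}
Resolve the projective closure of $X$ by blowing up at infinity. We obtain a projective manifold $Y$ with simple normal crossing boundary $E_1+\dots+E_N$ and an ample divisor $L=\sum l_iE_i$, with integers $l_i\geq1$. After blowing up strata, every nonempty $E_J=\bigcap_{i\in J}E_i$ is connected.

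Let $s_i$ be a defining section of $E_i$. Choose Hermitian metrics such that $x_i=-\log\|s_i\|\geq1$ and $\omega_Y=dd^c\sum l_ix_i$ is K\"ahler on $Y$. From now on $t=\sum l_ix_i$. This changes $t$ and $\deg$ only by bounded factors. For $y\in\RR^N$ put
\[
t(y)=\sum l_iy_i,\qquad a(y)=\sum(1+\ord_{E_i}\Omega)\,y_i,
\]
and let
\[
\widehat\Sigma=\bigcup_{E_J\neq\emptyset}\RR_{\geq0}^J,\qquad \Sigma=\widehat\Sigma\cap\{a=0\}.
\]
The cone complex $\Sigma$ has dimension $k$.

Our background metric is $g=\omega_Y+\sum dx_i\wedge d^cx_i$. Cover $Y$ by finitely many polydiscs whose coordinates $z_i$ are rational functions and in which the boundary is $\{z_1\cdots z_p=0\}$. In such a chart $g$ is uniformly equivalent to $\sum_{i\leq p}|dz_i/z_i|^2+\sum_{i>p}|dz_i|^2$. By translating and rescaling the coordinates, we make each $z\in X$ the center of a unit polydisc $\Delta_z\subset B_g(z,1)$ on which $g$ is uniformly Euclidean. The charts also give, for large $T$,
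\begin{equation}\label{eq:mu}
\mu\asymp e^{-2a(x)}dV_g,\qquad \mu(\{t\leq T\})\asymp T^k .
\end{equation}
The image of $x=(x_1,\dots,x_N)$ is at finite Hausdorff distance from $\widehat\Sigma$, and
\begin{equation}\label{eq:qi}
d_g(z,z')\leq C\,(1+|x(z)-x(z')|).
\end{equation}
Indeed, one changes $x$ by moving radially in a chart, and one changes charts at bounded cost by moving parallel to a connected stratum. Connectedness of the strata is used only here.

\subsection{Uniform estimates}
For an integer $A\geq1$, let $\cL_A$ be the set of continuous psh functions $\Psi$ on $X$ with $\Psi-At$ bounded. Mixed Monge-Amp\`ere measures of such functions have mass $A^nL^n$. If $\psi$ is continuous and psh on $\{t\leq(b+2)T\}$ and $|\psi|<AT$, then
\begin{equation}\label{eq:glue}
\max\{\psi,\,A(t-(b+1)T)\}
\end{equation}
extends to an element of $\cL_A$ which equals $\psi$ on $\{t\leq bT\}$. We write $\overline\Psi(z)=\sup_{B_g(z,1)}\Psi$.

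We use the following standard consequence of the Ohsawa-Takegoshi theorem \cite{Dem}. There are $q_0$ and $C$ such that for all $\Psi\in\cL_A$, all integers $q\geq1$ and all $z\in X$, some $f\in H^0(Y,(qA+q_0)L)$ satisfies
\begin{equation}\label{eq:OT}
\log|f(z)|=q\Psi(z)+q_0t(z),\qquad \int_X|f|^2e^{-2q\Psi-2q_0t}\,\omega_Y^n\leq C .
\end{equation}
The mean value inequality then gives $\log|f|\leq q\overline\Psi+Ct$ on $X$, with $C$ independent of $q$ and $A$.

\begin{lemma}\label{lem:doubling}
Let $\Psi\in\cL_A$, or let $\Psi=\log|f|$ with $0\neq f\in H^0(Y,AL)$. Then for $z,z'\in X$ and $r>0$,
\[
\overline\Psi(z')\leq\sup_{B_g(z,r)}\Psi+C_rA\,(1+d_g(z,z')),\qquad
\int_{B_g(z,1)}e^{c(\overline\Psi(z)-\Psi)/A}\,dV_g\leq C .
\]
\end{lemma}

\begin{proof}
We start with the classical length-area argument. Let $f$ be holomorphic on the unit disc and take each value at most $\nu$ times. Let $m(r)=\max_{|\zeta|\leq r}|f|$, fix $r<3/4$, and put $\lambda=\log(m(3/4)/m(r))$. Suppose $m(r)<s<m(3/4)$. By the maximum principle, $\{|f|=s\}$ separates the disc of radius $r$ from a connected set running from $|\zeta|=3/4$ to the unit circle. So its length is at least $c_r>0$. Integrating over $\{m(r)<|f|<m(3/4)\}$ and using the coarea formula, we get
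\[
(c_r\lambda)^2\leq\Big(\int|f'/f|\Big)^2\leq\pi\int|f'/f|^2\leq2\pi^2\nu\lambda .
\]
Hence $\lambda\leq C_r\nu$.

Each coordinate disc in $\Delta_z$ lies on an algebraic curve of bounded degree. On it, a section $f\in H^0(Y,AL)$ is constant or takes each value at most $CA$ times. Treating one variable at a time, we obtain for $\Psi=\log|f|$
\begin{equation}\label{eq:doubling}
\sup_{\frac34\Delta_z}\Psi\leq\sup_{r\Delta_z}\Psi+C_rA .
\end{equation}
For $\Psi\in\cL_A$, take $f_q$ as in \eqref{eq:OT} at a maximum point of $\Psi$ on the closure of $\frac34\Delta_z$. By continuity and the mean value inequality, $q^{-1}\log|f_q|\leq\Psi+o(1)$ locally uniformly as $q\to\infty$. So \eqref{eq:doubling} holds for $\Psi$ too.

The first assertion follows by applying \eqref{eq:doubling} along a chain of polydiscs. It shows that the functions $(\Psi-\overline\Psi(z))/A$ form a relatively compact family of psh functions on each polydisc near $z$. The uniform Skoda integrability theorem gives the second assertion.
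\end{proof}

The next lemma will turn estimates in measure into pointwise estimates.

\begin{lemma}\label{lem:abp}
Let $\psi,w$ be smooth psh functions on $B_g(z,1)$ with $(dd^c\psi)^n\leq\mu$ and $dd^cw\geq\kappa g$, where $0<\kappa\leq1$. If $\psi-w$ attains its minimum $m$ at $z$, then $\mu(\{\psi-w\leq m+1\})\geq c\kappa^{2n}$.
\end{lemma}

\begin{proof}
On the unit ball of $\Delta_z$ let $\Phi=\psi-w+c_0\kappa|\zeta|^2$, with $c_0\leq1$ so small that $dd^c\Phi\leq dd^c\psi$. For every $p\in\RR^{2n}$ with $|p|<c_0\kappa$, the function $\Phi-p\cdot\zeta$ has an interior minimum. On the set $\Gamma$ of these minimum points we have $\psi-w\leq m+1$ and $D^2\Phi\geq0$. Hence $\det D^2\Phi\leq C(\det\Phi_{i\bar j})^2\leq C(\det\psi_{i\bar j})^2$ on $\Gamma$. Since $\mu\leq C\,dV_g$, the area formula gives $c\kappa^{2n}\leq\int_\Gamma\det D^2\Phi\leq C\mu(\Gamma)$.
\end{proof}

\subsection{Pole orders}
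Let $\RR^J_{\geq0}$ be a cone of $\Sigma$. Near a general point of $E_J$, expand a regular function $f\neq0$ as $\sum_{e\in\mathbb Z^J}f_e(z')\prod_{i\in J}z_i^{-e_i}$, where $z'$ denotes coordinates along $E_J$. Put
\[
c_f(y)=\max\{e\cdot y: f_e\neq0\}.
\]
This is minus the monomial valuation of $f$ with weights $y$, and it is continuous on $\Sigma$. A primitive lattice point $y\in\Sigma$ defines a polar divisor on a toroidal blow-up, and $c_f(y)$ is the pole order of $f$ along it. We call $y$ \emph{generic} if its nonzero coordinates are linearly independent over $\mathbb Q$.

\begin{lemma}\label{lem:poles}
\begin{enumerate}
\item Let $y\in\Sigma$ be generic and let $V$ be a finite-dimensional space of regular functions. There are a basis $\theta_l$ of $V$ and points $z_T$ with $x(z_T)=Ty+O(1)$ such that, as $T\to\infty$ and uniformly in $\beta\neq0$,
\[
\sup_{B_g(z_T,1)}\log\Big|\sum\beta_l\theta_l\Big|=\max_l\big(\log|\beta_l|+Tc_{\theta_l}(y)\big)+O(1).
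\]
\item The function $c_f$ is Lipschitz with constant $C\deg f$.
\item If $(X,\Omega)$ has uniform poles, there is $\delta_0\in(0,\frac12]$ such that $c_f(y)\geq\delta_0\,t(y)\deg f$ for all $f\neq 0$ and $y\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $J$ be the support of $y$. Each $f$ has a single leading term, the one that maximizes $e\cdot y$. Choose a basis adapted to the filtration of $V$ by $c_f(y)$. Its leading terms are linearly independent. Let $z_T$ have coordinates $z_i=e^{-Ty_i}$ for $i\in J$, with $z'$ fixed. In rescaled coordinates around $z_T$, the functions $e^{-Tc_{\theta_l}(y)}\theta_l$ converge locally uniformly to these leading terms. This proves (1).

(2) At generic points this follows from (1) with $V=\CC f$ and Lemma \ref{lem:doubling}. Generic points are dense.

(3) Let $h=\inf_f c_f/\deg f$, over nonconstant $f$. This function is homogeneous of degree one and Lipschitz, and $h\geq\delta$ at all nonzero lattice points of $\Sigma$. By Dirichlet's approximation theorem, every ray of $\Sigma$ passes arbitrarily close to such lattice points. So $h\geq\delta/2$ somewhere on the ray, and hence $h>0$ on the whole ray. Compactness of $\Sigma\cap\{t=1\}$ finishes the proof.
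\end{proof}

\section{Separating variables in the Monge-Amp\`ere equation}\label{sec:separation}

Let $\rho(y)=t(y)+t(y)^2+\epsilon|y|^2$ and $\rho_R=\rho(x/R)$. For a small fixed $\epsilon>0$ we have
\begin{equation}\label{eq:rho}
dd^c\rho_R\geq R^{-1}\omega_Y+2\epsilon R^{-2}\sum dx_i\wedge d^cx_i .
\end{equation}
At most $k$ polar divisors pass through any point of $Y$, so $(dd^c\rho_R)^n\geq cR^{-n-k}\mu$. Fix $C_0$ such that
\[
P_R=C_0R^\alpha(\rho_R-1)\quad\text{satisfies}\quad(dd^cP_R)^n\geq\mu .
\]
For large $R$, the domain $X_R=\{\rho_R<1\}$ is smooth and strictly pseudoconvex, and $\{t<R/2\}\subset X_R\subset\{t<R\}$. For any smooth positive volume form on $\overline{X}_R$, the Monge-Amp\`ere equation with constant boundary values has a unique strictly psh solution that is smooth up to the boundary \cite{CKNS,GL}.

Let $\varphi\in C^\infty(\overline X_R)$ be psh and constant on the boundary, with $(dd^c\varphi)^n\leq\mu$. Comparison with $P_R$, and with $P_S$ for large $S<R/2$, gives
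\begin{equation}\label{eq:barrier}
P_R\leq\varphi-\varphi|_{\partial X_R}\leq0,\qquad \min_{t\leq S}\varphi\geq\min_{t=S}\varphi-3C_0S^\alpha .
\end{equation}
We extend $\varphi$ by $\varphi|_{\partial X_R}+P_R$ to a continuous psh function on $X$. We normalize it by $\max_{X_0}\varphi=0$, where $X_0$ is a fixed compact set with nonempty interior.

\begin{definition}
A sequence of such functions $\varphi_j$ on $X_{R_j}$, together with scales $T_j\to\infty$, is \emph{admissible} if either
\begin{enumerate}
\item[(I)] $T_j=R_j$, or
\item[(II)] $R_j/T_j\to\infty$, and $\Lambda^{-1}t^\alpha\leq\varphi_j\leq\Lambda t^\alpha$ on $X_{R_j}\cap\{t\geq T_j\}$ for some constant $\Lambda$.
\end{enumerate}
We write $T=T_j$ and $\psi_j=T^{1-\alpha}\varphi_j$, so that $(dd^c\psi_j)^n\leq T^{-k}\mu$.
\end{definition}

The following proposition extracts the mode that depends only on $x$. Functions on $\widehat\Sigma$ are extended to $\RR^N$ in any locally Lipschitz way.

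\begin{proposition}\label{prop:limit}
After passing to a subsequence, there is a locally Lipschitz function $u$ on $\widehat\Sigma$ with $u(0)=0$ such that, for all $b,\eta>0$:
\begin{enumerate}
\item $\overline\psi_j=Tu(x/T)+o(T)$ uniformly on $\{t\leq bT\}$;
\item the set $\{t\leq bT,\ \psi_j\leq Tu(x/T)-\eta T\}$ has $\mu$-measure $O(e^{-cT})$ for some $c>0$.
\end{enumerate}
In case {\rm(I)}, $u$ equals the constant $H=\lim T^{-1}\psi_j|_{\partial X_{R_j}}\geq0$ on $\{\rho=1\}$.
\end{proposition}

\begin{proof}
By \eqref{eq:barrier} and the maximum principle, $|\psi_j|\leq C_bT$ on $\{t\leq bT\}$ for every $b$. So \eqref{eq:glue} and Lemma \ref{lem:doubling} apply. Together with \eqref{eq:qi}, they give
\[
|\overline\psi_j(z)-\overline\psi_j(z')|\leq C_b(1+|x(z)-x(z')|)
\]
on this set, and $\overline\psi_j=O(1)$ on $X_0$. The Arzel\`a-Ascoli argument gives (1). Assertion (2) follows from the integral bound in Lemma \ref{lem:doubling}, because $O(T^n)$ unit balls cover $\{t\leq bT\}$. In case (I), \eqref{eq:barrier} shows that $\psi_j$ is within $O(1)$ of its boundary value at bounded distance from $\partial X_{R_j}$.
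\end{proof}

Lower bounds for $u$ are needed only on the smaller complex $\Sigma$, since $\mu$ is exponentially small away from it.

\begin{proposition}\label{prop:lower}
Let $\ell:\RR\to\RR$ be affine and nondecreasing. In case {\rm(II)} assume that $\ell(t)\leq u$ on $\Sigma$. In case {\rm(I)} assume this on $\Sigma\cap\{\rho\leq1\}$, and assume that $\ell(1)\leq H$. Then $\psi_j\geq T\ell(t/T)-o(T)$ on $X_{R_j}$.
\end{proposition}

\begin{proof}
In case (I) let $W=X_{R_j}$. In case (II) let $W=\{t<bT\}$, where $b\geq2$ is so large that $\ell(s)\leq\Lambda^{-1}s^\alpha$ for $s\geq b-1$. In both cases the conclusion holds on $X_{R_j}\setminus W$ and at bounded distance from $\partial W$.

Fix a small $\eta>0$ and put $w=T\ell(t/T)+\eta T\rho_T$. Then $dd^cw\geq c\eta T^{-1}g$ by \eqref{eq:rho}. Suppose that for infinitely many $j$,
\[
\min_{\overline W}(\psi_j-w)\leq-(2+\sup_W\rho_T)\,\eta T .
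\]
The minimum is then attained away from $\partial W$. By Lemma \ref{lem:abp}, the set $Z=W\cap\{\psi_j\leq T\ell(t/T)-\eta T\}$ has $\mu(Z)\geq c_\eta T^{-2n}$.

Choose $\eta'>0$ so small that $\ell(t/T)\leq u(x/T)+\eta/2$ on $W\cap\{a(x)\leq\eta'T\}$ for large $j$. The part of $Z$ in this set has exponentially small measure by Proposition \ref{prop:limit}(2). The rest has exponentially small measure by \eqref{eq:mu}. This is a contradiction. Since $\eta$ is arbitrary, the proposition follows.
\end{proof}

\section{Controlling the growth of the potential}\label{sec:growth}

In this section $(X,\Omega)$ has uniform poles.

\subsection{A Harnack inequality}
Let $u$ be the limit of an admissible sequence, and put
\[
U(s)=\max\{u(y):y\in\widehat\Sigma,\ t(y)\leq s\}\geq0 .
\]

\begin{proposition}\label{prop:harnack}
If $y\in\Sigma$ and $0<s\leq\delta_0t(y)$, then
\[
u(y)\geq\frac{\delta_0t(y)}{s}\,U(s).
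\]
In particular $u\geq0$ on $\Sigma$, and $\psi_j\geq-o(T)$ on $X_{R_j}$.
\end{proposition}

\begin{proof}
By continuity we may assume that $y$ is generic. Put $\lambda=\delta_0t(y)/s\geq1$ and $b=t(y)+1$. Choose $z_j$ with $t(z_j)\leq sT+O(1)$ and $\psi_j(z_j)=TU(s)+o(T)$.

Fix $q$. Extend $\psi_j$ from $\{t\leq(b+1)T\}$ by \eqref{eq:glue}, and apply \eqref{eq:OT} at $z_j$. We obtain functions $f_j$ in a fixed finite-dimensional space such that, for large $j$,
\[
\log|f_j(z_j)|\geq qT(U(s)-o(1)),\qquad \log|f_j|\leq qT\big(u(x/T)+\eta\big)\ \text{ on }\{t\leq bT\},
\]
where $\eta=(Cb+1)/q$. Write $f_j=\sum\beta_l\theta_l$ in the basis of Lemma \ref{lem:poles}(1). The upper bound on $X_0$ gives $\log|\beta_l|\leq2qT\eta$ for all $l$. The lower bound at $z_j$ gives an index $l$ with
\[
\log|\beta_l|+sT\deg\theta_l\geq qT(U(s)-\eta).
\]
For this index, Lemma \ref{lem:poles}(3) yields
\begin{align*}
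\log|\beta_l|+Tc_{\theta_l}(y)&\geq\lambda\big(\log|\beta_l|+sT\deg\theta_l\big)-(\lambda-1)\log|\beta_l|\\
&\geq qT(\lambda U(s)-3\lambda\eta).
\end{align*}
By Lemma \ref{lem:poles}(1), the left side is at most $qT(u(y)+2\eta)$. Letting $q\to\infty$ proves the inequality. The last assertion is Proposition \ref{prop:lower} with $\ell=0$.
\end{proof}

\subsection{Iteration over scales}
Let $\varphi_R$ be the normalized solution of $(dd^c\varphi_R)^n=\mu$ on $X_R$ with constant boundary values. The point of the next statement is that $K$ does not depend on $\Lambda$.

\begin{proposition}\label{prop:step}
There is a constant $K$ such that every admissible sequence $(\varphi_{R_j},T_j)$ satisfies, for each $b$,
\[
K^{-1}t^\alpha-o(T^\alpha)\leq\varphi_{R_j}\leq Kt^\alpha+o(T^\alpha)\quad\text{on }X_{R_j}\cap\{t\leq bT\}.
\]
\end{proposition}

\begin{proof}
It suffices to treat subsequences as in Proposition \ref{prop:limit}.

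\textbf{Step 1: the lower bound.} Let $s>0$, with $s\leq1/2$ in case (I). Take $A>2U(s)/s$ and put $w=A(t-sT/2)-\eta T$, with $\eta>0$ small. For large $j$ we have $w>\psi_j$ on $\{t=sT\}$. By Proposition \ref{prop:harnack} we have $w<\psi_j$ on $\{t\leq sT/2\}$. The comparison principle gives
\[
cs^k\leq T^{-k}\mu(\{t\leq sT/2\})\leq\int_X(dd^cw)^n=A^nL^n .
\]
Thus $U(s)\geq cs^\alpha$. By Proposition \ref{prop:harnack}, $u\geq U(\delta_0t)\geq c_1t^\alpha$ on $\Sigma$ in case (II), and on $\Sigma\cap\{\rho\leq1\}$ in case (I). In case (I) this also gives $H\geq c_1/4$, because $t\geq1/2$ on $\{\rho=1\}$.

Proposition \ref{prop:lower} therefore applies to every tangent line of $s\mapsto c_1s^\alpha/4$. Finitely many tangent lines approximate this function on $[0,b]$ to any given accuracy. This proves the lower bound.

\textbf{Step 2: the upper bound.} Let $s>0$, with $s<\delta_0/6$ in case (I), and put
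\[
\ell(\tau)=\frac{U(s)}{2s}\,(\delta_0\tau-s).
\]
Proposition \ref{prop:harnack} shows that $\ell(t)\leq u$ on $\Sigma$. In case (I), applying it at a point of $\Sigma\cap\{\rho=1\}$ also gives $\ell(1)\leq H$. Hence Proposition \ref{prop:lower} gives $\psi_j\geq TU(s)-o(T)$ on $\{t=3sT/\delta_0\}$. Since $\varphi_{R_j}\leq0$ on $X_0$, the second inequality in \eqref{eq:barrier} yields
\[
U(s)\leq3C_0(3s/\delta_0)^\alpha .
\]
Now use Proposition \ref{prop:limit}(1). In case (I), the remaining range $t\geq\delta_0T/6$ is covered by $\varphi_R\leq C_0R^\alpha$, which follows from \eqref{eq:barrier}.
\end{proof}

\begin{corollary}\label{cor:C0}
After adding a fixed constant to $\varphi_R$, we have $C^{-1}t^\alpha\leq\varphi_R\leq Ct^\alpha$ on $X_R$ for all large $R$.
\end{corollary}

\begin{proof}
Let $T(R)$ be the infimum of those $T\geq1$ for which $(2K)^{-1}t^\alpha\leq\varphi_R\leq2Kt^\alpha$ on $X_R\cap\{t\geq T\}$. Case (I) of Proposition \ref{prop:step} gives $T(R)/R\to0$.

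Suppose that $T(R_j)\to\infty$. Then $T_j=2T(R_j)$ defines an admissible sequence of type (II). By Proposition \ref{prop:step}, the same bounds hold on $\{T_j/4\leq t\leq T_j\}$ for large $j$. This contradicts the definition of $T(R_j)$. So $T(R)$ is bounded. On the remaining compact set, $\varphi_R$ is bounded by the maximum principle and \eqref{eq:barrier}.
\end{proof}

\section{Existence and completeness}\label{sec:existence}

Once the potentials are controlled, regularity and completeness follow from the maximum principle. The next proposition does not assume uniform poles.

\begin{proposition}\label{prop:complete}
Let $X_R=\{P_R<0\}$ be smooth bounded domains exhausting $X$, with psh defining functions satisfying $(dd^cP_R)^n\geq\mu$. Assume that $t\asymp R$ and $|dP_R|_g+|dd^cP_R|_g\leq R^C$ on $\partial X_R$. Let $\varphi_R\in C^\infty(\overline X_R)$ be psh and constant on $\partial X_R$, with
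\[
(dd^c\varphi_R)^n=\mu,\qquad C^{-1}t^\alpha\leq\varphi_R\leq Ct^\alpha .
\]
Then a subsequence converges smoothly on compact sets to a function $\varphi$. The metric $dd^c\varphi$ is complete, and $\sqrt\varphi$ has bounded gradient with respect to it.
\end{proposition}

\begin{proof}
Write $\varphi=\varphi_R$. We compute in the Ricci-flat metric $\varphi_{i\bar j}$, so that $\Delta\varphi=n$. Put $f=|\partial\varphi|^2$.

\textbf{Step 1: the boundary.} By comparison, $\varphi-\varphi|_{\partial X_R}=\gamma P_R$ with $0\leq\gamma\leq1$. On $\partial X_R$ we therefore have
\[
f=\frac{n\,d\varphi\wedge d^c\varphi\wedge(dd^c\varphi)^{n-1}}{\mu}
=\frac{n\gamma^{n+1}\,dP_R\wedge d^cP_R\wedge(dd^cP_R)^{n-1}}{\mu}\leq e^{CR},
\]
by \eqref{eq:mu}. Put $\sigma=R^{-1/(2n)}$. On $\partial X_R$ we have $\sigma\varphi\geq cR^{1+1/(2n)}$. So $f\leq\varphi e^{\sigma\varphi}$ there for large $R$.

\textbf{Step 2: the gradient estimate.} The Bochner formula gives $\Delta f=|\varphi_{ij}|^2+n$. Also $f_i=\varphi_{ij}\varphi_{\bar j}+\varphi_i$, so $|\partial f-\partial\varphi|^2\leq f|\varphi_{ij}|^2$. Where $f>0$, these combine to give
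\[
\Delta\log f\geq-\frac2f\operatorname{Re}\langle\partial\log f,\partial\varphi\rangle .
\]
Let $h(s)=\log s+\sigma s$. At an interior maximum of $\log f-h(\varphi)$ we have $\partial\log f=h'\partial\varphi$, and hence $0\geq-(n+2)h'-h''f$. This means $f\leq(n+2)\varphi(1+\sigma\varphi)$ at that point. Together with Step 1, we get
\begin{equation}\label{eq:gradient}
|\partial\varphi|^2\leq(n+2)\,\varphi\,e^{\sigma\varphi}\quad\text{on }X_R .
\end{equation}

\textbf{Step 3: convergence.} Fix $s$. Let $\chi$ be a cutoff function of $\varphi$ which equals $1$ on $\{\varphi\leq s\}$ and $0$ on $\{\varphi\geq s+1\}$. Its support lies in a compact set independent of $R$. By \eqref{eq:gradient}, $|\partial\chi|$ and $|\Delta\chi|$ are bounded.

Let $F$ be a coordinate function of $X\subset\CC^m$, and put $G=|\partial F|^2$. Then $\Delta G=|F_{ij}|^2$ and $|\partial G|^2\leq G|F_{ij}|^2$, so $\Delta(\chi^2G)\geq-CG$. Since $\Delta|F|^2=G$, the function $\chi^2G+C|F|^2$ is subharmonic. Hence $G\leq C_s$ on $\{\varphi\leq s\}$.

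This bounds $dd^c\varphi_R$ from below on compact sets, and the equation then bounds it from above. The Evans-Krylov and Schauder estimates give a smooth subsequential limit. It satisfies $|\partial\varphi|^2\leq(n+2)\varphi$ by \eqref{eq:gradient}. Thus $\sqrt\varphi$ is a proper function with bounded gradient, and the limit metric is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Corollary \ref{cor:C0} and Proposition \ref{prop:complete} give a complete metric $\omega=dd^c\varphi$ with $\omega^n=\mu$. They also give $\varphi\asymp t^\alpha$, and $t^{\alpha/2}\leq Cr$ at infinity. We claim that for large $T$,
\begin{equation}\label{eq:volume}
\mu\big(B_\omega(z,T^{\alpha/2})\big)\geq cT^k\quad\text{whenever }t(z)\leq T .
\end{equation}

If not, there is a sequence of such balls $B_j$ whose volume is $o(T^k)$. By the gradient estimate, $B_j\subset X_{R_j}$, where $R_j$ is a fixed multiple of $T$. Choose smooth functions $0<\gamma_j\leq1$ with $\gamma_j=1$ on $B_j$ and $\int_{X_{R_j}}\gamma_j\mu=o(R_j^k)$. The normalized solutions of $(dd^cw_j)^n=\gamma_j\mu$ with constant boundary values form an admissible sequence of type (I).

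Suppose that its limit has $H>0$. Since $u(0)=0$, there is $\eta>0$ such that
\[
w_j<v_j:=w_j|_{\partial X_{R_j}}+\tfrac12HR_j^\alpha(\rho_{R_j}-1)\quad\text{on }\{t\leq\eta R_j\}.
\]
The comparison principle gives $cR_j^k\leq\int_{\{w_j<v_j\}}(dd^cv_j)^n\leq\int\gamma_j\mu$, which is false. So $H=0$, and Proposition \ref{prop:harnack} shows that $w_j$ has oscillation $o(R_j^\alpha)$.

On the other hand, $\Delta_\omega w_j\geq n$ on $B_j$ by the arithmetic-geometric mean inequality. By Laplacian comparison, $w_j$ minus a small fixed multiple of the squared distance to the center is subharmonic on $B_j$. So the oscillation of $w_j$ is at least $cR_j^\alpha$. This contradiction proves \eqref{eq:volume}.

All the balls in \eqref{eq:volume} lie in $\{t\leq CT\}$. By \eqref{eq:mu}, only a bounded number of them can be pairwise disjoint. The set $\{t\leq T\}$ is connected for large $T$, because $t$ has no critical points near infinity. So its diameter is at most $CT^{\alpha/2}$. Therefore $r\asymp t^{\alpha/2}$, and \eqref{eq:mu} gives the volume growth.
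\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigid}]
The divisor $D=\{s=0\}$ is irreducible and ample. Since $(M,D)$ is log canonical, $X=M\setminus D$ with $\Omega=s^{-1}$ is logarithmic. Its polar divisors $E$ satisfy $\ord_ED=A_M(E)$, where $A_M$ is the log discrepancy.

Superrigidity is equivalent to the following condition \cite[Theorem 1.26]{CS}: for every linear system $\mathcal M\subset|-qK_M|$ without fixed components, the pair $(M,\frac1q\mathcal M)$ is canonical. That is, $\ord_E\mathcal M\leq q(A_M(E)-1)$ for all prime divisors $E$ over $M$.

Write a nonconstant regular function on $X$ as $f=F/s^q$, with $F$ not divisible by $s$. Then $\deg f\leq Cq$. Apply the condition to the pencil spanned by $F$ and $s^q$. For a polar divisor $E$ we have $\ord_Es^q=qA_M(E)$, so $\ord_EF\leq q(A_M(E)-1)$. Thus $f$ has a pole of order at least $q$ along $E$, and Theorem \ref{thm:main} applies.
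\end{proof}

\section{Polynomial rate of convergence}\label{sec:rate}

We now prove Theorem \ref{thm:cover}. Take $Y=M$ and $L=D$, so that $k=n$, $\alpha=2$ and $\mu\asymp dV_g$. All functions below are invariant under the covering involution, and therefore descend to $\CC^n$. The only disconnected stratum of $D$ consists of two conjugate points. So \eqref{eq:qi} holds after replacing $z'$ by its conjugate if necessary.

Put $y_i=\log^+|z_i|$ and $\xi_i=1+\frac12\log(1+|z_i|^2)$. These functions are psh and differ from $x_i$ by bounded functions. Call a function on $\RR^n$ \emph{even} if it is even in each variable. Call $Q(s)=\frac12\sum c_is_i^2$ \emph{normalized} if all $c_i>0$ and $\prod c_i=1$, and put $G_r=\{Q\leq r^2\}$.

By scaling we may assume that the form in Theorem \ref{thm:cover} is normalized. Scale $\Omega$ so that
\begin{equation}\label{eq:flat}
\mu=\Big(1+O\big(\textstyle\sum e^{-y_i}\big)\Big)(dd^cQ(y))^n\quad\text{when all $y_i$ are large.}
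\end{equation}
Let $\MA$ denote the real Monge-Amp\`ere measure. If $u$ is even and convex and $\gamma$ is even, continuous and compactly supported, the usual formula for torus-invariant psh functions gives
\begin{equation}\label{eq:toric}
\int_X\gamma(y)\,(dd^cu(y))^n=2^{1-n}n!\int_{\RR^n}\gamma\,d\MA(u).
\end{equation}

\subsection{Approximation by the model equation}
In the next lemma the constants are uniform as $Q$ ranges over a compact set of normalized forms.

\begin{lemma}\label{lem:approx}
There are $\epsilon_*,\delta>0$ such that the following holds for large $T$. Let $\varphi$ be a smooth invariant psh solution of $(dd^c\varphi)^n=\mu$ on $\{y\in G_{4T}\}$ with $|\varphi-Q(y)|\leq\epsilon_*T^2$. Then there is an even convex solution $v$ of $\det D^2v=1$ on $G_1$, with uniform bounds on all derivatives, such that
\[
|\varphi-T^2v(y/T)|\leq CT^{2-\delta}\quad\text{on }\{y\in G_T\}.
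\]
\end{lemma}

\begin{proof}
Put $\psi=\varphi/T$ and
\[
u(s)=T^{-2}\max\{\varphi: y_i\leq T|s_i|\text{ for all }i\}.
\]
The function $u$ is even, and it is convex by Hadamard's theorem. It satisfies $|u-Q|\leq\epsilon_*$ on $G_4$.

\textbf{Step 1: pointwise separation.} Near $\{y\in G_{3T}\}$, the function $\psi$ agrees with an element of $\cL_A$, where $A$ is bounded. To see this, glue as in \eqref{eq:glue}, first using the psh function $\sqrt{Q(y)}$ and then using $t$. The maximum defining $u$ is attained where $y_i=T|s_i|$. So Lemma \ref{lem:doubling} gives $\overline\psi=Tu(y/T)+O(1)$, and
\begin{equation}\label{eq:small}
\mu\big(\{y\in G_{3T},\ \psi\leq Tu(y/T)-\sqrt T\}\big)\leq Ce^{-c\sqrt T}.
\end{equation}

Let $s_0\in G_2$ have nonnegative coordinates. Since $u$ is even, it has a supporting affine function $\ell$ at $s_0$ with nonnegative slopes. If $\epsilon_*$ is small, then $\ell\leq Q-\frac12$ near $\partial G_3$. The function $w=T\ell(\xi/T)+\sqrt T\rho_T$ satisfies
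\[
w=T\ell(y/T)+O(\sqrt T),\qquad dd^cw\geq cT^{-3/2}g .
\]
Suppose that the minimum of $\psi-w$ on $\{y\in G_{3T}\}$ is below $-C_1\sqrt T$, with $C_1$ large. It is then attained away from the boundary, and Lemma \ref{lem:abp} contradicts \eqref{eq:small}. Since $s_0$ is arbitrary, we conclude that
\begin{equation}\label{eq:pointwise}
|\psi-Tu(y/T)|\leq C\sqrt T\quad\text{on }\{y\in G_{2T}\}.
\end{equation}

\textbf{Step 2: the equation for $u$.} Let $\gamma$ be even, smooth and supported in $G_{3/2}$, and put $\psi'=Tu(y/T)$. Then
\[
\int\gamma(x/T)\big((dd^c\psi)^n-(dd^c\psi')^n\big)
=\sum_{i=0}^{n-1}\int(\psi-\psi')\,dd^c\gamma(x/T)\wedge(dd^c\psi)^i\wedge(dd^c\psi')^{n-1-i}.
\]
By \eqref{eq:rho}, $\pm dd^c\gamma(x/T)\leq C\|\gamma\|_{C^2}T^{-1}dd^c(T\rho_T)$. The functions $\psi$, $\psi'$ and $T\rho_T$ agree with elements of $\cL_A$ near the support, so their mixed masses are bounded. By \eqref{eq:pointwise}, the right side is $O(T^{-1/2})\|\gamma\|_{C^2}$. Replacing $x$ by $y$ on the left costs $O(T^{-1})\|\gamma\|_{C^1}$. Using \eqref{eq:flat} and \eqref{eq:toric}, we obtain
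\begin{equation}\label{eq:weak}
\Big|\int\gamma\,d\MA(u)-\int\gamma\,ds\Big|\leq CT^{-1/2}\|\gamma\|_{C^2}.
\end{equation}
Put $\sigma=T^{-1/(8n)}$. Mollifying at scale $T^{-1/8}$ shows that the left side is at most $C\sigma\|\gamma\|_{C^{1/n}}$ for even H\"older functions $\gamma$ supported in $G_{7/5}$.

\textbf{Step 3: comparison.} The convex set $S=\{u<3/2\}$ lies between $G_{6/5}$ and $G_{7/5}$. Let $v$ be the convex solution of $\det D^2v=1$ in $S$ with $v=3/2$ on $\partial S$. It is even, bounded in $C^{1/n}(\overline S)$, and has uniform interior derivative bounds; see \cite{Fi}.

Put $\tilde u=u-3/2$, $\tilde v=v-3/2$, $\eta=\sqrt\sigma$ and $\gamma=((1+\eta)\tilde v-\tilde u)_+$, extended by zero outside $S$. For each $\tau>0$, the comparison of gradient images gives
\[
\MA(u)(\{\gamma>\tau\})\geq(1+\eta)^n\,|\{\gamma>\tau\}|.
\]
Integrating in $\tau$ and using Step 2, we get $\eta\int\gamma\leq C\sigma$. Since $\gamma$ is uniformly H\"older, $\sup\gamma\leq CT^{-\delta}$ for some $\delta=\delta(n)>0$. The same argument, with the inequality reversed, applies to $(\tilde u-(1-\eta)\tilde v)_+$. Hence $|u-v|\leq CT^{-\delta}$ on $S$, and \eqref{eq:pointwise} finishes the proof.
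\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Let $P=Q(\xi)+\epsilon(t-\sum\xi_i)$ with $0<\epsilon\leq\min c_i$. Then $dd^cP\geq cg$ and $P=Q(y)+O(t)$. Solve $(dd^c\varphi_R)^n=\mu$ on $X_R=\{P<R^2\}$ with boundary value $R^2$. The solution is invariant by uniqueness. For a large fixed $C_2$, the function $P_R=C_2(P-R^2)$ satisfies the hypotheses of Proposition \ref{prop:complete}, and $P_R\leq\varphi_R-R^2\leq0$. Extend $\varphi_R$ by $R^2+P_R$ outside $X_R$.

\textbf{Step 1: the largest scale.} Define $u$ as in Lemma \ref{lem:approx}, with $T=R$. Then $u=1+O(1/R)$ on $\partial G_1$, and $\varphi_R=R^2+O(R)$ at bounded distance from $\partial X_R$. So every supporting function $\ell$ of $u$ satisfies $R\ell(y/R)\leq\psi+O(1)$ near $\partial X_R$. The boundary entered Step 1 of that lemma only through such an inequality. Hence \eqref{eq:pointwise} holds on $X_R$, and \eqref{eq:weak} holds for test functions supported in the interior of $G_1$. Every limit of $u$ as $R\to\infty$ thus solves $\det D^2u=1$ in $G_1$ with boundary value $1$, and so equals $Q$. This proves
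\[
|\varphi_R-Q(y)|=o(R^2)\quad\text{on }X_R .
\]

\textbf{Step 2: passing to a smaller scale.} Suppose that, up to an additive constant, $|\varphi_R-Q_j(y)|\leq\epsilon_jT_j^2$ on $\{Q_j(y)\leq16T_j^2\}$. Here $Q_j$ is normalized and close to $Q$, $\epsilon_j\leq\epsilon_*$, and $T_j$ is large. Let $v$ be given by Lemma \ref{lem:approx}.

The difference $v-Q_j$ solves a linear elliptic equation with uniformly smooth coefficients. So its $C^3$ norm near the origin is at most $C(\epsilon_j+T_j^{-\delta})$. Since $v$ is even, its second order Taylor polynomial at $0$ is $v(0)+Q_{j+1}$, with $Q_{j+1}$ normalized. Put $T_{j+1}=\theta T_j$. Taylor's theorem gives the hypothesis at scale $T_{j+1}$, with
\[
\epsilon_{j+1}\leq C\theta\,\epsilon_j+C\theta^{-2}T_j^{-\delta},\qquad |Q_{j+1}-Q_j|\leq C(\epsilon_j+T_j^{-\delta}).
\]
Fix $\theta$ so small that $C\theta\leq1/2$.

\textbf{Step 3: summation.} By Step 1 we may start with $T_0=R/8$, $Q_0=Q$ and $\epsilon_0=o(1)$. The numbers $T_j^{-\delta}$ increase geometrically, so
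\[
\sum_{i\leq j}\epsilon_i+|Q_j-Q|\leq C(\epsilon_0+T_j^{-\delta}).
\]
The iteration therefore continues until $T_j$ falls below a constant independent of $R$. Normalize $\varphi_R$ to vanish at a fixed point with $y=0$. Then the additive constant at step $j$ is at most $\epsilon_jT_j^2$ in absolute value. We conclude that
\[
|\varphi_R-Q(y)|\leq o(1)\,t^2+Ct^{2-\delta}\quad\text{on }X_R,\text{ as }R\to\infty .
\]
After adding a constant, Proposition \ref{prop:complete} gives a complete Calabi-Yau metric whose potential is $\varphi=Q(y)+O(t^{2-\delta})$.

Finally, consider a point with $t=T$ and $\min y_i\geq\eta T$, and use $T^{-1}\log z_i$ as coordinates on a local universal cover. On a ball of fixed size, $T^{-2}\varphi$ is within $O(T^{-\delta})$ of the flat potential. By \eqref{eq:flat}, the ratio of the two volume forms tends to $1$ exponentially, and so do all its derivatives to $0$. Savin's small perturbation theorem \cite{Sa}, in the form used in \cite{Li}, states that under such smallness conditions the interior $C^2$ distance between the potentials is bounded by a constant times the size of these two errors. This gives the last assertion.
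\end{proof}

\section{Discussion and questions}\label{sec:discussion}

\subsection{Examples}

\begin{example}
We check that \eqref{eq:example} is covered by Corollary \ref{cor:rigid} and has depth $n$. Its divisor at infinity is
\[
D=\{z_0z_1\cdots z_n+z_1^{n+1}+\dots+z_n^{n+1}=0\}\subset\PP^n .
\]
The only singular point of $D$ is $o=[1:0:\dots:0]$. By Bertini's theorem the closure $M\subset\PP^{n+1}$ is smooth for general $P$.

Blow up $o$ in $M$. Since $D$ has multiplicity $n$ there, the exceptional divisor $\PP^{n-1}$ is a polar divisor with a simple pole. The strict transform of $D$ cuts out the coordinate hyperplanes on it. So $(M,D)$ is log canonical by inversion of adjunction.

For all weights on $z_1,\dots,z_n$ close to the ray through $(1,\dots,1)$, the leading monomial of $D$ at $o$ is $z_1\cdots z_n$. A unimodular cone of such weights gives $n$ polar divisors through one point.
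\end{example}

\begin{proposition}
If $M\subset\PP^{n+1}$ is a smooth hypersurface of degree $n+1$ and $n\geq3$, then the metrics of Corollary \ref{cor:rigid} have holonomy $SU(n)$.
\end{proposition}

\begin{proof}
The hyperplane section $D$ has isolated singularities. So a general hyperplane section of $X$ is a smooth affine hypersurface transverse to infinity, and has the homotopy type of a wedge of $(n-1)$-spheres. By the affine Lefschetz theorem, $X$ is $(n-2)$-connected. Logarithmic forms inject into cohomology \cite{Del}, so $H^n(X,\CC)\neq0$.

A nontrivial K\"ahler splitting of $X$ would have Stein factors, one of them of dimension at most $n-2$. That factor would be acyclic, which forces $H^n(X,\CC)=0$. So the metric is irreducible. By Berger's classification its holonomy is $SU(n)$, or $Sp(n/2)$ with $n\geq4$.

In the second case there is a parallel holomorphic $2$-form $\tau\neq0$. By \eqref{eq:glue},
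\[
\int_{\{t\leq T\}}\tau\wedge\bar\tau\wedge\omega_Y^{n-2}\leq C\int_{\{t\leq T\}}\omega^2\wedge\omega_Y^{n-2}\leq CT^{2(\alpha-1)} .
\]
So $\tau$ has at most simple poles on $Y$. Being closed, it is logarithmic. This contradicts $H^2(X,\CC)=0$.
\end{proof}

\subsection{Asymptotics and uniqueness}
Theorem \ref{thm:main} determines the potential only up to bounded factors. The work of Blum-Liu \cite{BL} and Y.~Li \cite{Li2} suggests that its leading term solves an optimal transport problem on $\Sigma$.

\begin{question}
Under the hypotheses of Theorem \ref{thm:main}, is there only one complete metric $dd^c\varphi$ with volume form $\mu$ and $\varphi\asymp t^\alpha$? Does its rescaled potential converge to a homogeneous function on $\Sigma$?
\end{question}

Without uniform poles uniqueness fails. Theorem \ref{thm:cover} gives an $(n-1)$-parameter family of such metrics with the same volume form.

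\end{document}
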